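\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Cartan subalgebras and elementary equivalence]{Absence of Cartan subalgebras in factors elementarily equivalent to a free group factor}
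\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A II$_1$ factor elementarily equivalent to a free group factor has no Cartan subalgebra, and indeed no diffuse regular amenable subalgebra. The proof rests on a form of strong solidity for ultrapowers, obtained without free entropy and without weak amenability.
\end{abstract}

\maketitle

Voiculescu proved in \cite{Vo} that the free group factors $L(\bbF_n)$ have no Cartan subalgebras, and hence do not arise from the group measure space construction. Ozawa and Popa strengthened this to strong solidity (\cite{OP}), and Ioana extended the absence of Cartan subalgebras to free products (\cite{Io}). These are theorems about isomorphism classes. Less is known about how the standard constructions interact with first-order theories. Direct integrals and tensor products with type I algebras preserve elementary equivalence (Farah and Ghasemi, \cite{FG}), while free products do not (Peterson, \cite{Pe}). For crossed products there is a more basic question. Can the theory of a II$_1$ factor rule out the existence of a Cartan subalgebra?

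The proofs just mentioned do not answer it. The theory of $L(\bbF_n)$ has continuum many separable models (\cite[Theorem~4.3]{FHS3}), and every separable Connes embeddable algebra is contained in one of them. A model therefore need not be solid or weakly amenable. Free entropy applies to a factor into which $L(\bbF_2)$ embeds existentially (\cite{KE}), but elementary equivalence does not provide such an embedding. Peterson recently separated the theory of $L(\bbF_n)$ from those of property (T) factors and of matrix ultraproducts (\cite[Theorems~1.1 and~1.2]{Pe}). As he points out, his structure theorem applies equally to $L(\bbZ\wr\bbF_n)$, which has a Cartan subalgebra. We answer the question positively.

\begin{thm}\label{T.main}
Let $M$ be the free product of a countable family $(M_i)_{i\in I}$, $|I|\geq 2$, of separable diffuse tracial von Neumann algebras, each of which is either amenable or a II$_1$ factor with property $\Gamma$. If $N\equiv M$, then $N$ has no diffuse regular amenable von Neumann subalgebra.

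In particular, for $2\leq n\leq\infty$, no factor elementarily equivalent to $L(\bbF_n)$ has a Cartan subalgebra.
\end{thm}

Thus no ultrapower of $L(\bbF_n)$ is isomorphic to an ultrapower of a crossed product $A\rtimes\Lambda$ with $A$ diffuse and amenable, whatever the group $\Lambda$ and the trace-preserving action. For example, $L(\bbF_2)$ is not elementarily equivalent to $L(\bbZ\wr\bbF_2)$ or to $L(\bbZ^2\rtimes\mathrm{SL}_2(\bbZ))$. To our knowledge, these are the first complete theories of II$_1$ factors shown to have no model with a Cartan subalgebra.

The main step is the following analog of strong solidity for ultrapowers.

\begin{thm}\label{T.solid}
Let $M$ be as in Theorem~\ref{T.main}, let $G$ be a countable group of unitaries in $M^\cU$ such that $G'\cap M^\cU=\bbC$, and let $\e>0$. Then there are matrix subalgebras $F_k\subseteq M$ with the following property. If $A\subseteq M^\cU$ is any amenable subalgebra normalized by $G$, then every unitary in $A$ is within $\e$ of $\prod_\cU F_k$.
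\end{thm}

For one separable $A$ this follows from hyperfiniteness. The point is that a single sequence $(F_k)$ works for all $A$ at once, and even for the zero set of a definable predicate (Theorem~\ref{T.radical}). This is what allows information to pass to elementary submodels, in which $A$ need not be definable.

In \S\ref{S.cancellation} we bound mixed moments in a free product by means of a variant of the Cotlar identity of Mei and Ricard (\cite{MR}), whose estimates were first applied to ultraproducts by Houdayer and Ioana (\cite{HI}). In \S\ref{S.absorption} we deduce an absorption theorem, in the tradition of Popa's asymptotic orthogonality (\cite{Po83}). In \S\ref{S.solid} we combine it with the malleable deformation of Ioana, Peterson, and Popa (\cite{IPP}), also used in \cite{Io} and \cite{Pe}. We run this deformation for a different time in each coordinate of the ultrapower. Theorem~\ref{T.main} is proved in \S\ref{S.proof}.

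\section{Preliminaries}

We refer to \cite{AP} for II$_1$ factors and bimodules, and to \cite{BYBHU} and \cite{FHS2} for their model theory.

\subsection{Conventions}
Subalgebras are unital von Neumann subalgebras, and `separable' means having separable predual. The trace is denoted by $\tau$, the unitary group of $P$ by $U(P)$, and the trace-preserving conditional expectation onto $B$ by $E_B$. Distances refer to $\|\cdot\|_2$. A subalgebra of $N$ is \emph{regular} if its unitary normalizer generates $N$, and \emph{Cartan} if it is also maximal abelian. A \emph{matrix subalgebra} is a finite-dimensional subfactor. We write $a^g=gag^*$, and call a group $G\subseteq U(P)$ \emph{irreducible in $P$} if $G'\cap P=\bbC$.

Fix a nonprincipal ultrafilter $\cU$ on $\bbN$. For $x\in P^\cU$ we write $(x_k)$ for a representing sequence with $\|x_k\|\leq\|x\|$, chosen to consist of unitaries if $x$ is a unitary. Limits in $k$ are taken along $\cU$.

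Except in \S\ref{S.cancellation} and \S\ref{S.Connes}, $M$ is the algebra from Theorem~\ref{T.main}. It is a II$_1$ factor, and $M'\cap M^\cU=\bbC$ (see \cite{Ue}). We use the following facts about a separable II$_1$ factor $N$.
\begin{enumerate}
\item[(F1)] If $A\subseteq N$ and $\|[x,a]\|_2\leq\e$ for all $a\in U(A)$, then $\|x-E_{A'\cap N}(x)\|_2\leq\e$.
\item[(F2)] The unit ball of a finite-dimensional subalgebra of $N$ is contained, up to any prescribed error, in a matrix subalgebra. Every matrix subalgebra commutes with one of its unitary conjugates.
\item[(F3)] The diagonal embedding $N\to N^\cU$ extends to an embedding of $N*L(\bbF_\infty)$ (Popa, \cite{Po95}).
\end{enumerate}

If $G$ is a countable group, there is a state $\Av$ on $\ell^\infty(G)$ such that
\begin{equation}\label{eq.mean}
\Av_g\langle\rho(g)\xi,\eta\rangle=\langle p_\rho\xi,\eta\rangle
\end{equation}
for every unitary representation $\rho$, where $p_\rho$ is the projection onto the invariant vectors. Indeed, take a symmetric probability measure $\mu$ of full support with $\mu(1)\geq 1/2$. The powers of the positive contraction $\rho(\mu)$ converge strongly to $p_\rho$, so any weak$^*$ cluster point of the convolution powers of $\mu$ will do.

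\subsection{Bimodules}
For $B\subseteq M$ let $\cH_B=L^2(M)\otimes_BL^2(M)$. The bimodule $\cH_\bbC$ is called \emph{coarse}. If $\cH$ is an $M$-bimodule, let $\cH^\cU$ consist of those vectors $\xi$ in the Hilbert space ultrapower of $\cH$ for which the functionals $\langle\,\cdot\,\xi,\xi\rangle$ and $\langle\xi\,\cdot\,,\xi\rangle$ on $\ell^\infty(M)$ descend to normal functionals on $M^\cU$. This is an $M^\cU$-bimodule (compare \cite{GHS}). It contains every sequence $(\xi_k)$ for which there is a constant $C$ such that $\|m\xi_k\|+\|\xi_km\|\leq C\|m\|_4$ for all $k$ and all $m\in M$. A vector $\xi$ is \emph{$G$-central} if $g\xi=\xi g$ for all $g\in G$.

\subsection{A definable substitute for amenability}

\begin{definition}\label{D.f}
Let $G=\{g_1,g_2,\dots\}$ be a group of unitaries in a tracial von Neumann algebra $P$. For $a\in U(P)$ put
\[
f^P(a)=\inf_{x\in U(P)}\sum_{i,j\geq1}2^{-i-j}\,\|[xa^{g_i}x^*,a^{g_j}]\|_2,
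\]
and let $\cA(G,P)$ be the zero set of $f^P$.
\end{definition}

Since the unitary group is definable, $f$ is a definable predicate with parameters in $G$. The set $\cA(G,P)$ is invariant under conjugation by $G$. If $P$ is an ultrapower then the infimum is attained. Replacing the parameters $g_j$ by unitaries $g_j'$ changes the value of $f^P$ by at most $8\sum_j2^{-j}\|g_j-g'_j\|_2$.

\begin{lemma}\label{L.amenable}
If $P$ is a II$_1$ factor and $A\subseteq P$ is amenable and normalized by $G$, then $U(A)\subseteq\cA(G,P)$.
\end{lemma}

\begin{proof}
For $a\in U(A)$, the elements $a^g$ generate a separable amenable algebra, which is hyperfinite by \cite{Co}. Now apply (F2), which holds in every II$_1$ factor.
\end{proof}

\begin{lemma}\label{L.saturation}
Suppose that $G\subseteq U(P^\cU)$, that $B_k\subseteq P$ are subalgebras, and that $\dist(a,\prod_\cU B_k)<\e$ for all $a\in\cA(G,P^\cU)$. Then there is $\delta>0$ such that the same inequality holds for all unitaries $a$ with $f^{P^\cU}(a)\leq\delta$.
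\end{lemma}

\begin{proof}
The ultraproduct of the structures $(P,\dist(\cdot,B_k))$ is countably saturated.
\end{proof}

\section{Cancellation in free products}\label{S.cancellation}

In this section $M$ and $Q$ are arbitrary tracial von Neumann algebras and $P=M*Q$. Let $K$ be the linear span of the words $q_1m_1q_2\cdots m_{r-1}q_r$, where $r\geq1$ and all $q_j\in Q$ and $m_j\in M$ have trace zero. Products of subspaces denote linear spans. The space $X=MKM$ is orthogonal to $M$, and $M+X$ is the $*$-algebra generated by $M$ and $Q$. Multiplication identifies the algebraic tensor product $M\odot K\odot M$ with $X$, isometrically for $\|\cdot\|_2$. Hence
\begin{equation}\label{eq.coarse}
L^2(P)\ominus L^2(M)=L^2(M)\otimes L^2(K)\otimes L^2(M),
\end{equation}
where $L^2(K)$ is the closure of $K$. Norms of matrices over $P$ are computed with the unnormalized trace $\Tr\otimes\tau$.

The proof of the first lemma adapts the method of \cite[\S3]{MR}.

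\begin{lemma}\label{L.Cotlar}
Let $e_1,\dots,e_n\in M$ be orthonormal and let $Y=(y_{ij})$ be a finite matrix with $n$ rows and entries in $KM$. Let $y$ be the row with entries $y_j=\sum_ie_iy_{ij}$. Then $\|Y\|_4\leq3\|y\|_4$.
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{eq.KMK}
KMK\subseteq\bbC+KM+MK.
\end{equation}
Let $\kappa=wq$ and $\kappa'=q'w'$ be two of the words spanning $K$, where $q$ and $q'$ are the letters at the indicated ends. For $m\in M$, the element $\kappa m\kappa'$ equals $\tau(m)\tau(qq')ww'$ modulo $K$. If $w$ or $w'$ is the empty word then $ww'\in\bbC+KM+MK$. Otherwise $ww'$ is a shorter product of the same form as $\kappa m\kappa'$. So \eqref{eq.KMK} follows by induction.

Define linear maps $\lambda_i$ and $\rho_l$ on $M+X$ that vanish on $M$ and satisfy
\[
\lambda_i(m\kappa m')=\tau(e_i^*m)\,\kappa m',\qquad \rho_l(m\kappa m')=\tau(m'e_l)\,m\kappa
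\]
for $\kappa\in K$. Each $\lambda_i$ commutes with each $\rho_l$. By Bessel's inequality, $\sum_i\|\lambda_i(b)\|_2^2$ and $\sum_l\|\rho_l(b)\|_2^2$ are at most $\|b\|_2^2$. For $b\in\bbC+KM+MK$ we have
\begin{equation}\label{eq.Cotlar}
\delta_{ip}\delta_{lq}(b-\tau(b))=\delta_{lq}\lambda_i(e_pb)+\delta_{ip}\rho_l(be_q^*)-\lambda_i\rho_l(e_pbe_q^*).
\end{equation}
Indeed, if $b\in KM$ then the first term on the right is $\delta_{ip}\delta_{lq}b$ and the other two cancel. The case $b\in MK$ is symmetric, and for scalar $b$ all terms vanish.

By \eqref{eq.KMK} we may apply \eqref{eq.Cotlar} to the entry $z_{pq}$ of $YY^*$. Summing over $p$ and $q$ gives
\[
z_{il}=\tau(z_{il})+\lambda_i((yY^*)_l)+\rho_l((Yy^*)_i)-\lambda_i\rho_l(yy^*).
\]
The scalar matrix $(\tau(z_{il}))$ is positive and has trace $\tau(yy^*)\leq\|yy^*\|_2$. Bessel's and H\"older's inequalities now yield
\[
\|Y\|_4^2=\|YY^*\|_2\leq2\|yY^*\|_2+2\|yy^*\|_2\leq2\|y\|_4\|Y\|_4+2\|y\|_4^2,
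\]
and so $\|Y\|_4\leq(1+\sqrt3)\|y\|_4$.
\end{proof}

A product of elements of $X$ can have nonzero trace only if letters cancel at one of the junctions. The next lemma bounds this cancellation by coefficients of the coarse bimodule, independently of the lengths of the words involved.

\begin{lemma}\label{L.moments}
There are a multiple $\cK$ of the coarse $M$-bimodule and a map $R\colon\{x\in P\mid E_M(x)=0\}\to\cK$ with the following properties.
\begin{enumerate}
\item\label{R.1} $R(vxw)=w^*R(x)w$ for all $v,w\in U(M)$.
\item\label{R.2} $\|mR(x)\|$ and $\|R(x)m\|$ are at most $90\|x\|^2\|m\|_4$ for all $m\in M$.
\item\label{R.3} $\langle R(x),R(y)\rangle\geq0$ for all $x$ and $y$.
\item\label{R.4} If $2\leq n\leq4$, $E_M(x_j)=0$, $\|x_j\|\leq2$, and $m\in M$ is a contraction, then
\[
|\tau(x_1\cdots x_nm)|\leq C\sum_{j<n}\langle R(x_j),R(x_{j+1}^*)\rangle^{1/2},
\]
where $C$ is a universal constant.
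\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=L^2(M)$, on which $M$ acts by left multiplication. We work in $B(H\oplus\bbC)\bar\otimes P$ and identify $P$ with the corner corresponding to $\bbC$. Define three linear maps on $X$ by setting, for $x=m\kappa m'$ with $\kappa\in K$,
\[
x^\ell=|m\rangle\otimes\kappa m',\qquad x^r=\langle m'^*|\otimes m\kappa,\qquad x^{\ell r}=|m\rangle\langle m'^*|\otimes\kappa.
\]
These are a column, a row, and a matrix over $P$, and $\langle m'^*|m\rangle=\tau(m'm)$. Note that $(x^*)^r=(x^\ell)^*$ and $(x^*)^{\ell r}=(x^{\ell r})^*$. Lemma~\ref{L.Cotlar}, applied with $y$ equal to $x$, to $x^*$, and to the row $x^r$, gives
\begin{equation}\label{eq.L4}
\|x^\ell\|_4\leq3\|x\|_4,\qquad\|x^r\|_4\leq3\|x\|_4,\qquad\|x^{\ell r}\|_4\leq9\|x\|_4.
\end{equation}
By Kaplansky's theorem $X$ is $\|\cdot\|_4$-dense in the kernel of $E_M$, so the three maps extend to this kernel by continuity.

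Let $\cK=L^2(B(H)\bar\otimes P)=H\otimes\bar H\otimes L^2(P)$, with $M$ acting on both sides through $B(H)$. This is a multiple of the coarse bimodule. Put
\[
R(x)=(x^r)^*x^r+(x^{\ell r})^*x^{\ell r}.
\]
This is a positive operator, which gives \eqref{R.3}. For $m\in M$ we have $(xm)^r=x^r(m\otimes1)$ and $(xm)^{\ell r}=x^{\ell r}(m\otimes1)$. Multiplying $x$ on the left by a unitary in $M$ multiplies $x^r$ and $x^{\ell r}$ on the left by unitaries. This gives \eqref{R.1}. Together with \eqref{eq.L4} it also gives $\|R(x)m\|\leq90\|x\|_4\|xm\|_4$, and \eqref{R.2} follows because $R(x)$ is self-adjoint.

To prove \eqref{R.4}, for $S\subseteq\{1,\dots,n-1\}$ let $\Pi_S$ be the product obtained from $x_1\cdots x_n$ by giving $x_j$ the superscript $\ell$ if $j-1\in S$ and the superscript $r$ if $j\in S$. Suppose first that $x_j=m_j\kappa_jm_j'$. Then $\Pi_S$ is obtained from $x_1\cdots x_n$ by replacing $m'_jm_{j+1}$ with its trace for each $j\in S$. Hence $\sum_S(-1)^{|S|}\Pi_S$ is obtained by subtracting from every $m_j'm_{j+1}$ its trace, and therefore belongs to $X$. By linearity and continuity,
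\[
\sum_S(-1)^{|S|}\tau(\Pi_Sm)=0
\]
for all $x_j$ in the kernel of $E_M$. The term with $S=\emptyset$ is $\tau(x_1\cdots x_nm)$. If $j\in S$, then $\Pi_S$ has adjacent factors $Y\in\{x_j^r,x_j^{\ell r}\}$ and $Z\in\{x_{j+1}^\ell,x_{j+1}^{\ell r}\}$, and
\[
\|YZ\|_2^2=(\Tr\otimes\tau)(Y^*YZZ^*)\leq\langle R(x_j),R(x_{j+1}^*)\rangle.
\]
There are at most two other factors, each of $\|\cdot\|_4$-norm at most $18$. Since $\|m\|_p\leq1$ for all $p$, H\"older's inequality gives $|\tau(\Pi_Sm)|\leq18^2\|YZ\|_2$.
\end{proof}

\section{The absorption theorem}\label{S.absorption}

In this section $M$ is as in Theorem~\ref{T.main}, and $G$ is a countable group of unitaries irreducible in $M^\cU$.

\begin{lemma}\label{L.central}
If $\cH$ is a direct sum of copies of $\cH_\bbC$ and of the bimodules $\cH_{M_i}$, then $\cH^\cU$ has no nonzero $G$-central vector.
\end{lemma}

\begin{proof}
For $B=\bbC$ and for $B=M_i$ there is a weakly null sequence of unitaries $c_n\in M$ such that
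\begin{equation}\label{eq.cn}
\lim_n\tau(xc_nzc_n^*)=\tau(E_B(x)E_B(z))\qquad(x,z\in M).
\end{equation}
For $B=\bbC$ this follows from (F3). For $B=M_i$, our assumption on $M_i$ provides a weakly null central sequence of unitaries in $M_i$. It satisfies \eqref{eq.cn} because $L^2(M)\ominus L^2(M_i)$ is a multiple of the coarse $M_i$-bimodule.

Suppose that $\xi\in\cH^\cU$ is a $G$-central unit vector. Represent it by vectors $\xi_k$ that are finite sums of elementary tensors. Let $d_k,d_k'\in L^1(M)$ be the densities of $\langle\,\cdot\,\xi_k,\xi_k\rangle$ and $\langle\xi_k\,\cdot\,,\xi_k\rangle$. The two normal states of $M^\cU$ given by $\xi$ are $G$-invariant, so they are equal to $\tau$. Hence $d_k$ and $d_k'$ tend to $1$ in $\|\cdot\|_1$. After replacing $\xi_k$ with $1_{[0,2]}(d_k)\,\xi_k\,1_{[0,2]}(d_k')$, which does not change $\xi$, we may assume that $d_k\leq2$ and $d_k'\leq2$.

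Fix $k$ and write $\xi_k=\bigoplus_s\sum_lx_{sl}\otimes_{B_s}z_{sl}$. Put $\zeta_{s,n}=\sum_lx_{sl}c_{s,n}z_{sl}\in M$, where $(c_{s,n})_n$ satisfies \eqref{eq.cn} for $B_s$. As $n\to\infty$, these elements are bounded, their traces tend to $0$, and
\[
\sum_s\langle x\zeta_{s,n}z,\zeta_{s,n}\rangle\to\langle x\xi_kz,\xi_k\rangle\qquad(x,z\in M).
\]
In particular, the pair $(\sum_s\zeta_{s,n}\zeta_{s,n}^*,\sum_s\zeta_{s,n}^*\zeta_{s,n})$ converges weakly to $(d_k,d_k')$. By Mazur's theorem, convex combinations over arbitrarily large values of $n$ approximate $(d_k,d_k')$ in $\|\cdot\|_2$. Absorb the square roots of the weights into the elements $\zeta_{s,n}$. We obtain, for each $k$, a finite family $(\eta_{k,j})_j$ in $M$ such that
\[
\Big\|\sum_j\eta_{k,j}\eta_{k,j}^*\Big\|_2\leq3,\qquad\Big\|\sum_j\eta_{k,j}^*\eta_{k,j}\Big\|_2\leq3,
\]
and such that $\sum_j\|\eta_{k,j}\|_2^2\to1$ and $\sum_j\omega_k(\eta_{k,j})\to0$. Here $\omega_k$ is the quadratic form
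\[
\omega_k(\eta)=|\tau(\eta)|^2+\sum_i2^{-i}\|[g_{i,k},\eta]\|_2^2.
\]

Let $\eta_k=\sum_j\gamma_j\eta_{k,j}$, where the $\gamma_j$ are independent standard complex Gaussian variables. Then $\bbE\|\eta_k\|_2^2\to1$, $\bbE\,\omega_k(\eta_k)\to0$, and
\[
\bbE\|\eta_k\|_4^4=\Big\|\sum_j\eta_{k,j}\eta_{k,j}^*\Big\|_2^2+\Big\|\sum_j\eta_{k,j}^*\eta_{k,j}\Big\|_2^2\leq18.
\]
By the Paley--Zygmund inequality, the probability that $\|\eta_k\|_2\geq1/2$ is bounded away from zero for $\cU$-almost all $k$. By Markov's inequality we can therefore choose values of $\eta_k$ that are bounded in $\|\cdot\|_4$ and satisfy $\lim_k\|\eta_k\|_2\geq1/2$ and $\omega_k(\eta_k)\to0$. A sequence bounded in $\|\cdot\|_4$ defines a vector in $L^2(M^\cU)$. This vector is nonzero, $G$-central, and orthogonal to $1$, contradicting the irreducibility of $G$.
\end{proof}

Now let $Q$ be any tracial von Neumann algebra and $P=M*Q$. For $x\in P^\cU$ write $x^\circ=x-E_{M^\cU}(x)$. If $x$ commutes with $G$ then so does $x^\circ$. By \eqref{eq.coarse} and Lemma~\ref{L.central}, it follows that \emph{$G$ is irreducible in $P^\cU$}.

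\begin{lemma}\label{L.intertwiner}
Suppose that $a,b,c\in P^\cU$ satisfy $a^gc=cb^g$ for all $g\in G$. Then $a\in M^\cU$ or $c\in M^\cU$.
\end{lemma}

\begin{proof}
We may assume that $a$, $b$, and $c$ are contractions. Put $y_g=c^{\circ*}(a^{\circ*})^g$ and
\[
\varphi(g)=\tau(y_ga^gc)=\tau(y_gcb^g).
\]
The first expression is $\tau((a^{\circ*}a)^g\,cc^{\circ*})$. Since $G$ is irreducible in $P^\cU$, \eqref{eq.mean} gives
\[
\Av\varphi=\tau(a^{\circ*}a)\,\tau(cc^{\circ*})=\|a^\circ\|_2^2\,\|c^\circ\|_2^2.
\]
With $b_0=b-b^\circ$ and $c_0=c-c^\circ$, the second expression is
\[
\tau(y_gc^\circ(b^\circ)^g)+\tau(y_gc^\circ b_0^g)+\tau((b^\circ)^gy_gc_0)+\tau(y_gc_0b_0^g).
\]
Each of the four terms has the form $\tau(x_1\cdots x_nm)$, where $2\leq n\leq4$, $m\in M^\cU$, and the $x_j$ are orthogonal to $M^\cU$. Of any two adjacent $x_j$, one is fixed and the other is a fixed element conjugated by $g$.

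Apply Lemma~\ref{L.moments} in each coordinate, to representing sequences in the kernel of $E_M$. It shows that $|\varphi(g)|$ is bounded by a finite sum of terms $C\langle g\xi g^*,\eta\rangle^{1/2}$, where $\xi,\eta\in\cK^\cU$ do not depend on $g$ and $\langle g\xi g^*,\eta\rangle\geq0$. By Lemma~\ref{L.central} and \eqref{eq.mean}, $\Av_g\langle g\xi g^*,\eta\rangle=0$. The Cauchy--Schwarz inequality gives $\Av|\varphi|=0$. Hence $a^\circ=0$ or $c^\circ=0$.
\end{proof}

\begin{theorem}\label{T.absorption}
If $G$ is irreducible in $M^\cU$, then $\cA(G,(M*Q)^\cU)\subseteq M^\cU$. In particular, every amenable subalgebra of $(M*Q)^\cU$ normalized by $G$ is contained in $M^\cU$.
\end{theorem}

\begin{proof}
Suppose that $a\in\cA(G,P^\cU)$ and $a\notin M^\cU$. Choose a unitary $x\in P^\cU$ such that $xa^hx^*$ commutes with $a^g$ for all $g,h\in G$. By Lemma~\ref{L.intertwiner}, $xa^hx^*\in M^\cU$ for all $h\in G$.

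View $P$ inside $M*Q*Q$, and let $\beta$ be the automorphism of this algebra that fixes $M$ and exchanges the two copies of $Q$. Its ultrapower, also denoted $\beta$, fixes each $xa^hx^*$. So the unitary $c=x^*\beta(x)$ satisfies $a^hc=c\beta(a)^h$ for all $h\in G$. By Lemma~\ref{L.intertwiner}, applied with $Q*Q$ in place of $Q$, we have $c\in M^\cU$. Therefore $a=c\beta(a)c^*\in\beta(P)^\cU$. But $a^\circ$ is orthogonal to $\beta(P)^\cU$, and so $a^\circ=0$, a contradiction.

The second assertion follows by Lemma~\ref{L.amenable}.
\end{proof}

\section{Strong solidity for ultrapowers}\label{S.solid}

\subsection{A uniform version of Connes's theorem}\label{S.Connes}

In this subsection $M$ is any separable II$_1$ factor. Peterson proved a quantitative form of the implication from amenability to hyperfiniteness in \cite{Pe}, following \cite{Co} and \cite{Ha}. We need a version that handles an infinite set of unitaries uniformly, so we include a proof along similar lines.

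\begin{lemma}\label{L.circular}
Let $S\colon M\to M$ be a unital, trace-preserving, completely positive map of finite rank. Then there is a circular element $c\in M^\cU$ with $\|c\|_2=1$ and $\|c\|=2$ such that $\tau(c^*xcy)=\tau(S(x)y)$ for all $x,y\in M$.
\end{lemma}

\begin{proof}
The functional $x\otimes y^{\mathrm{op}}\mapsto\tau(S(x)y)$ is positive, and it is a finite sum of products of normal functionals. It is therefore a normal state on $M\bar\otimes M^{\mathrm{op}}$, equal to $\langle x\eta y,\eta\rangle$ for some $\eta\in\cH_\bbC$. The vector $\eta$ is tracial on both sides.

We use Shlyakhtenko's construction (\cite{Sh}) on the full Fock space of the $M$-bimodule $\cH_\bbC\oplus\overline{\cH_\bbC}$. There, $M$ and the operators $\ell(\zeta)+\ell(\bar\zeta)^*$, for $\zeta$ bounded on both sides, generate a copy of $M*L(\bbF_\infty)$ whose trace is the vacuum state. Here $\ell(\zeta)$ is the creation operator. Let $c=\ell(\eta)+\ell(\bar\eta)^*$. Since $\eta$ is tracial, $\ell(\eta)$ and $\ell(\bar\eta)$ are isometries. Their ranges are orthogonal to each other and to the vacuum, so $c$ is a standard circular element. Also, $\tau(c^*xcy)=\langle x\eta y,\eta\rangle$. It remains to apply (F3).
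\end{proof}

\begin{lemma}\label{L.Connes}
For every $\e>0$ there is $\gamma>0$ with the following property. Suppose that $M$ is normally represented on a Hilbert space $H$, and that $h$ is a positive trace class operator on $H$ such that $\|\Tr(h\,\cdot\,)-\tau\|_{M_*}\leq\gamma$. Then there is a matrix subalgebra $F\subseteq M$ such that $\dist(a,F)\leq\e$ for all $a$ in
\[
\cW=\{a\in U(M)\mid\|aha^*-h\|_1\leq\gamma\}.
\]
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities bounded by a universal function of $\gamma$ that tends to $0$ with $\gamma$. We may assume that $H$ contains $L^2(M)$.

First we move $h$ by $o(1)$ in trace norm so that it has finite rank and induces exactly $\tau$. Approximate $h$ by a positive operator $h_0$ of finite rank, and let $d\in L^1(M)$ be the density of $\Tr(h_0\,\cdot\,)$, so that $\|d-1\|_1\leq2\gamma$. Let $e=1_{[0,1+\sqrt\gamma]}(d)$. Then $\tau(d(1-e))=o(1)$, so $h_1=(1+\sqrt\gamma)^{-1}eh_0e$ is within $o(1)$ of $h$. Its density $d_1$ is at most $1$. Add to $h_1$ the positive rank one operator given by the vector $(1-d_1)^{1/2}\in L^2(M)$. The result $\tilde h$ is as required.

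Write $\tilde h=\int_0^\infty1_{(t,\infty)}(\tilde h)\,dt=\sum_s\lambda_sp_s$, where the $p_s$ are the finitely many nonzero values of the integrand. Equip $D=\bigoplus_sB(p_sH)$ with the trace $\sum_s\lambda_s\Tr$, and identify it with a subalgebra of $M$ by a trace-preserving embedding. The map $S(x)=\bigoplus_sp_sxp_s$ from $M$ to $D$ is unital, completely positive, and trace-preserving. Connes's inequality (\cite[Lemma~1.2.6]{Co}) says that positive trace class operators $h'$ and $h''$ satisfy
\begin{multline*}
\int_0^\infty\|1_{(t,\infty)}(h')-1_{(t,\infty)}(h'')\|_{\mathrm{HS}}^2\,dt\\
\leq\|h'^{1/2}-h''^{1/2}\|_{\mathrm{HS}}\,\|h'^{1/2}+h''^{1/2}\|_{\mathrm{HS}}.
\end{multline*}
Together with the Powers--St\o rmer inequality it gives, for $a\in\cW$,
\[
1-\|S(a)\|_2^2=\frac12\sum_s\lambda_s\|p_s-ap_sa^*\|_{\mathrm{HS}}^2\leq\|\tilde h-a\tilde ha^*\|_1^{1/2}=o(1).
\]

Let $c\in M^\cU$ be given by Lemma~\ref{L.circular}. For $a\in\cW$, expanding the squares gives
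\[
\|ac-cS(a)\|_2^2=\|c^*a-S(a)c^*\|_2^2=1-\|S(a)\|_2^2=o(1).
\]
The distribution of $c^*c$ is fixed and has no atom at $0$. So the polar part $v$ of $c$ is a unitary, and $\|v-c\,p(c^*c)\|_2\leq\e/20$ for a polynomial $p$ that depends only on $\e$. The element $c\,p(c^*c)$ intertwines $a$ and $S(a)$ up to an error $o(1)$ multiplied by a constant depending on $p$. Hence, if $\gamma$ is small enough,
\[
\|a-vS(a)v^*\|_2\leq\e/6\qquad(a\in\cW).
\]
Since $D$ is finite-dimensional, it follows that $\cW$ has a finite $\e/2$-net $\cW_0$. Choose $k$ such that $\|a-v_kS(a)v_k^*\|_2\leq\e/4$ for all $a\in\cW_0$. Every element of $\cW$ is then within $3\e/4$ of the unit ball of $v_kDv_k^*$, and (F2) completes the proof.
\end{proof}

\subsection{The deformation}

We return to $M=*_{i\in I}M_i$. Let $\bbF$ be the free group on generators $s_i$, $i\in I$, with canonical unitaries $u_s\in L(\bbF)$, and let $P=M*L(\bbF)$. Write $u_i=u_{s_i}$, and define $u_i^t$ for real $t$ using the principal branch of the logarithm. As in \cite{IPP}, let $\alpha_t$ be the automorphism of $P$ that acts on each free factor $M_i*\{u_i\}''$ as $\Ad u_i^t$. Let $\sigma$ be the automorphism that fixes $M$ and sends each $u_i$ to $u_i^*$. Then $(\alpha_t)$ is a pointwise $\|\cdot\|_2$-continuous flow, and $\sigma\alpha_t=\alpha_{-t}\sigma$. The following computation is standard.

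\begin{lemma}\label{L.endpoint}
The $M$-bimodule $L^2(P)$, with the actions $x\cdot\xi\cdot y=\alpha_1(x)\xi y$, is a direct sum of copies of $\cH_\bbC$ and of the bimodules $\cH_{M_i}$.
\end{lemma}

\begin{proof}
The algebras $M_{s,i}=u_sM_iu_s^*$, for $(s,i)\in\bbF\times I$, are freely independent. If $P_0$ is the algebra they generate, then $L^2(P)=\bigoplus_sL^2(P_0)u_s$. Identify the $s$-th summand with $L^2(P_0)$. Then $M$ acts on it from the left through $*_iM_{s_i,i}$ and from the right through $*_iM_{s,i}$. These two free products share the free factor $B=M_{s,i}$ if $s=s_i$. If $s$ is not one of the $s_i$ they share none, and we put $B=\bbC$.

Thus $P_0=B*D_1*D_2*D_3$, with $M$ acting from the left as $B*D_1$ and from the right as $B*D_2$. The closed span of $(B*D_1)(B*D_2)$ is a copy of $\cH_{M_i}$ or of $\cH_\bbC$, respectively. Every reduced word outside it factors uniquely as $w_1ww_2$. Here $w_1$ is a word in $B$ and $D_1$, $w_2$ is a word in $B$ and $D_2$, and $w$ is a nonempty word that begins with a letter from $D_2$ or $D_3$ and ends with a letter from $D_1$ or $D_3$. So the orthogonal complement is a multiple of $\cH_\bbC$.
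\end{proof}

\subsection{Proof of Theorem~\ref{T.solid}}

By Lemma~\ref{L.amenable}, it suffices to prove the following.

\begin{theorem}\label{T.radical}
If a countable group $G$ is irreducible in $M^\cU$ and $\e>0$, then there are matrix subalgebras $F_k\subseteq M$ such that $\dist(a,\prod_\cU F_k)\leq\e$ for all $a\in\cA(G,M^\cU)$.
\end{theorem}

\begin{proof}
Write $\cA=\cA(G,M^\cU)$. Let $\gamma$ be given by Lemma~\ref{L.Connes}, and put $\delta=\gamma/33$. We first find an automorphism that keeps $\cA$ close to $M^\cU$ but moves some element of $G$ away from it.

\begin{claim}\label{C.theta}
There are automorphisms $\theta_k$ of $P$ and an element $w\in G$ such that $\theta=(\theta_k)$ satisfies $\|\theta(w)^\circ\|_2\geq1/2$, and $\|\theta(a)^\circ\|_2\leq\delta$ for all $a\in\cA$.
\end{claim}

\begin{proof}
Define continuous functions
\[
\Delta_k(t)=\inf_{v\in U(P)}\sum_j2^{-j}\|\alpha_t(g_{j,k})v-vg_{j,k}\|_2.
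\]
We have $\Delta_k(0)=0$, and $\lim_k\Delta_k(1)>0$ by Lemmas~\ref{L.central} and~\ref{L.endpoint}. By Theorem~\ref{T.absorption} and Lemma~\ref{L.saturation}, we can fix $0<\eta<\lim_k\Delta_k(1)$ such that every unitary $b\in P^\cU$ with $f^{P^\cU}(b)\leq8\eta$ satisfies $\|b^\circ\|_2\leq\delta$.

For $\cU$-almost all $k$, let $t_k$ be the least positive number with $\Delta_k(2t_k)=\eta$. Then $\Delta_k(t_k)<\eta$. Choose a unitary $v_k$ witnessing this, and put $\theta_k=\Ad v_k^*\circ\alpha_{t_k}$. We have $\sum_j2^{-j}\|\theta(g_j)-g_j\|_2\leq\eta$. If $a\in\cA$, then the predicate $f$ formed with the parameters $\theta(g_j)$ vanishes at $\theta(a)$. Hence $f^{P^\cU}(\theta(a))\leq8\eta$, and so $\|\theta(a)^\circ\|_2\leq\delta$.

Let $y$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{\theta(g)\,\sigma\theta(g)^*\mid g\in G\}$. Then $\theta(g)y=y\,\sigma\theta(g)$ for all $g\in G$. Since $\theta$ is an automorphism, $\theta(G)$ is irreducible in $P^\cU$. So $yy^*$ is a scalar, and $y$ is a multiple of a unitary. Write $\alpha=(\alpha_{t_k})$ and $v=(v_k)$. Then
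\[
\theta(g)=v^*\alpha(g)v,\qquad\sigma\theta(g)=\sigma(v)^*\alpha^{-1}(g)\sigma(v),
\]
and therefore $y'=\alpha(vy\sigma(v)^*)$ satisfies $\alpha^2(g)y'=y'g$ for all $g\in G$. Since $\Delta_k(2t_k)=\eta>0$, this forces $y=0$.

Consequently some $w\in G$ has $\operatorname{Re}\tau(\theta(w)\,\sigma\theta(w)^*)\leq1/2$, that is, $\|\theta(w)-\sigma\theta(w)\|_2\geq1$. As $\sigma$ fixes $M^\cU$, we get $\|\theta(w)^\circ\|_2\geq1/2$.
\end{proof}

Let $z=\theta(w)^\circ$, represented by $z_k=\theta_k(w_k)-E_M(\theta_k(w_k))$. Using \eqref{eq.coarse}, view $z_k$ as a vector $\xi_k$ in the $P$-bimodule $L^2(P)\otimes L^2(K)\otimes L^2(P)$. For $p\in P$ we have
\[
\langle p\xi_k,\xi_k\rangle=\tau(pd_k),\quad\text{where }d_k=E_M(z_kz_k^*)\leq1.
\]
Hence $\|p\xi_k\|\leq\|p\|_2$, and similarly $\|\xi_kp\|\leq\|p\|_2$.

Let $a\in\cA$. Then $a'=w^*aw\in\cA$ and $\theta(a)\theta(w)=\theta(w)\theta(a')$. Let $b$ and $b'$ be the conditional expectations of $\theta(a)$ and $\theta(a')$ onto $M^\cU$. Claim~\ref{C.theta} gives $\|b\theta(w)-\theta(w)b'\|_2\leq2\delta$. Projecting onto the orthogonal complement of $M^\cU$, we get $\|bz-zb'\|_2\leq2\delta$. Therefore
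\begin{equation}\label{eq.xi}
\lim_k\|\theta_k(a_k)\xi_k-\xi_k\theta_k(a_k')\|\leq4\delta.
\end{equation}
Let $h_k$ be the positive trace class operator on $L^2(P)$ determined by $\Tr(h_kT)=\langle(T\otimes1\otimes1)\xi_k,\xi_k\rangle$. Multiplying $\xi_k$ on the right by a unitary does not change this functional, and $\|\xi_k\|\leq1$. So \eqref{eq.xi} implies
\begin{equation}\label{eq.h}
\lim_k\|[\theta_k(a_k),h_k]\|_1\leq8\delta\qquad(a\in\cA).
\end{equation}

The element $d=(d_k)$ has trace $\lim_k\Tr h_k=\|z\|_2^2\geq1/4$. Since $\theta(G)$ is irreducible in $P^\cU$, there is a finitely supported probability measure $\nu$ on $G$ such that
\[
\Big\|\tau(d)^{-1}\sum_g\nu(g)\,\theta(g)d\theta(g)^*-1\Big\|_2<\delta.
\]
Represent each $g$ in the support of $\nu$ by unitaries $g^{(k)}$, and put
\[
h'_k=(\Tr h_k)^{-1}\sum_g\nu(g)\,\theta_k(g^{(k)})\,h_k\,\theta_k(g^{(k)})^*.
\]
For $\cU$-almost all $k$, the functional $\Tr(h_k'\,\theta_k(\cdot))$ on $M$ is within $\delta$ of $\tau$. Apply Lemma~\ref{L.Connes} to $h_k'$ and to the representation $\theta_k$ of $M$ on $L^2(P)$, and let $F_k$ be the resulting matrix subalgebra.

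Since $\cA$ is invariant under conjugation by $G$, \eqref{eq.h} gives
\[
\lim_k\|[\theta_k(a_k),h'_k]\|_1\leq32\delta<\gamma\qquad(a\in\cA).
\]
Thus for every $a\in\cA$ we have $\dist(a_k,F_k)\leq\e$ for $\cU$-almost all $k$.
\end{proof}

\section{Application to elementary equivalence}\label{S.proof}

The algebras $F_k$ need not be visible in an elementary submodel of $M^\cU$. The following lemma extracts a first-order consequence of their existence. It says that $A$ almost commutes with one of its conjugates, and that every normalizer of $A$ can be imitated by an element that almost commutes with this conjugate.

\begin{lemma}\label{L.transfer}
Suppose that $N\equiv M$ is generated by a countable group $G$ of unitaries that normalizes an amenable subalgebra $A\subseteq N$. Then there is $x\in U(N)$ with the following properties.
\begin{enumerate}
\item\label{X.1} $\|[xax^*,b]\|_2\leq1/10$ for all $a,b\in U(A)$.
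\item\label{X.2} For every $u\in G$ there is $c\in N$ with $\|c\|\leq2$ and $\|c\|_2\geq9/10$ such that, for all $a\in U(A)$,
\[
\|[a,x^*cx]\|_2\leq1/10\quad\text{and}\quad\|[a,u^*c]\|_2\leq1/10.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N$ is separable, we may assume that $N\preceq M^\cU$. We first show that $G$ is irreducible in $M^\cU$. As $M'\cap M^\cU=\bbC$, for every $\e>0$ there are a constant $C$ and a finite tuple $\bar y$ in $M$ such that all contractions $z\in M$ satisfy
\[
\|z-\tau(z)\|_2\leq\e+C\sum_j\|[z,y_j]\|_2.
\]
By elementary equivalence the same holds in $N$, with $2\e$ in place of $\e$, for some tuple in $N$. By elementarity it then holds for this tuple and all contractions in $M^\cU$. Thus $G'\cap M^\cU=N'\cap M^\cU=\bbC$.

By Theorem~\ref{T.radical} and Lemma~\ref{L.saturation}, there are an ultraproduct $F=\prod_\cU F_k$ of matrix subalgebras of $M$ and a constant $L$ such that
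\begin{equation}\label{eq.dist}
\dist(a,F)\leq\tfrac1{100}+Lf(a)\qquad(a\in U(M^\cU)).
\end{equation}
Choose unitaries $x_k\in M$ such that $x_kF_kx_k^*$ commutes with $F_k$, and let $x=(x_k)$.

Let $u\in U(M^\cU)$. The II$_1$ factor $(x_kF_kx_k^*)'\cap M$ contains $F_k$. Apply Lemma~\ref{L.circular} in this factor to the map $b\mapsto E_{F_k}(u_k^*E_{F_k}(b)u_k)$. The resulting element $\tilde c$ of its ultrapower satisfies
\[
\|b\tilde c-\tilde ca\|_2=\|bu_k-u_ka\|_2\qquad(a,b\in F_k),
\]
as one sees by expanding the squares. Since $F_k$ is finite-dimensional, some coordinate $c_k$ of $\tilde c$ satisfies this equality up to $1/k$ for all contractions $a,b\in F_k$. The element $c=(c_k)$ of $M^\cU$ commutes with $xFx^*$, and it satisfies $\|c\|\leq2$, $\|c\|_2=1$, and $\|bc-ca\|_2=\|bu-ua\|_2$ for all $a,b\in F$.

Let $\psi(x,u,c,a,b)$ be the maximum of the four formulas
\begin{gather*}
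1-\|c\|_2,\qquad\|[xax^*,b]\|_2,\qquad\|[xax^*,c]\|_2,\\
\|bc-ca\|_2-\|bu-ua\|_2.
\end{gather*}
For $x$, $u$, $c$ as above and arbitrary unitaries $a$ and $b$, comparison with $E_F(a)$ and $E_F(b)$ shows that $\psi\leq4\dist(a,F)+4\dist(b,F)$. By \eqref{eq.dist}, $M^\cU$ therefore satisfies
\[
\inf_x\,\sup_u\,\inf_{\|c\|\leq2}\,\sup_{a,b}\ \big(\psi(x,u,c,a,b)-4Lf(a)-4Lf(b)\big)\leq\tfrac8{100},
\]
where $x$, $u$, $a$, and $b$ range over unitaries. The left-hand side is a limit of sentences with parameters in $G$, uniformly over all models, so $N$ satisfies the same inequality. By Lemma~\ref{L.amenable}, $f$ vanishes on $U(A)$. This gives $x\in U(N)$ satisfying \eqref{X.1}, and taking $b=uau^*$ gives \eqref{X.2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Suppose that $N\equiv M$ has a diffuse regular amenable subalgebra $A$. By the Downward L\"owenheim--Skolem theorem and a closing-off argument, there is a countable subgroup $G$ of the normalizer of $A$ that contains a Haar unitary of $A$ and satisfies $G''\preceq N$. Replace $N$ with $G''$, and $A$ with the algebra generated by the $G$-conjugates of this Haar unitary. The new algebra $A$ is still diffuse and amenable, and it is normalized by $G$.

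Since $N$ is a factor, $G$ acts ergodically on the center $Z(A)$. So $Z(A)$ is either finite-dimensional or diffuse, and in the latter case we replace $A$ with $Z(A)$. Let $B=A'\cap N$, which is also normalized by $G$, and let $x$ be given by Lemma~\ref{L.transfer}.

\smallskip
\noindent\emph{Case 1: $Z(A)$ is finite-dimensional.} By Lemma~\ref{L.transfer}\eqref{X.1} and (F1),
\begin{equation}\label{eq.case1}
\|E_B(xax^*)\|_2\geq9/10\qquad(a\in U(A)).
\end{equation}
Let $(a_n)$ be any weakly null sequence in $U(A)$. Then $\|E_B(a_ny)\|_2\to0$ for every $y\in N$. To see this, we may replace $y$ by its conditional expectation onto the algebra generated by $A$ and $B$, and then assume that $y=ab$ with $a\in A$ and $b\in B$. In that case $E_B(a_ny)=E_{Z(A)}(a_na)b\to0$.

For $v,w\in G$, apply this to the sequence $(va_nv^*)$ and to $y=vw^*$. We get $\|E_B(va_nw^*)\|_2\to0$. Since the span of $G$ is dense in $N$, it follows that $\|E_B(xa_nx^*)\|_2\to0$. This contradicts \eqref{eq.case1}.

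\smallskip
\noindent\emph{Case 2: $A$ is abelian.} Let $u\in G$, take $c$ as in Lemma~\ref{L.transfer}\eqref{X.2}, and put $b=E_B(x^*cx)$ and $b'=E_B(u^*c)$. By (F1), both $xbx^*$ and $ub'$ are within $1/10$ of $c$. Since $\|c\|_2\geq9/10$, we get $|\langle ub',xbx^*\rangle|\geq1/2$.

Independently of $u$, choose a contraction $x_0=\sum_j\lambda_jv_j$ in the linear span of $G$ with $\|x-x_0\|_2\leq1/32$. As $\|b\|,\|b'\|\leq2$, we have
\[
\tfrac14\leq|\langle ub',x_0bx_0^*\rangle|\leq4\sum_{j,l}|\lambda_j\lambda_l|\,\|E_B(v_lv_j^*u)\|_2.
\]
For the second inequality we used $\tau(v_lb^*v_j^*ub')=\tau(b'(v_lb^*v_l^*)\,v_lv_j^*u)$ and $v_lb^*v_l^*\in B$. Thus there are a finite set $Z\subseteq G$ and $\kappa>0$ such that, in the basic construction $\langle N,e_B\rangle$,
\[
\sum_{z\in Z}\Tr(ue_Bu^*\,ze_Bz^*)=\sum_{z\in Z}\|E_B(z^*u)\|_2^2\geq\kappa\qquad(u\in G).
\]
We now use the averaging argument behind Popa's intertwining theorem. The element of least $L^2$-norm in the closed convex hull of $\{ue_Bu^*\mid u\in G\}$ is a nonzero positive operator of finite trace that commutes with $N$. Since $A\subseteq B$, we have $B'\cap N=Z(B)$. Hence $N'\cap\langle N,e_B\rangle$ consists of the right multiplications by elements of $Z(B)$. So there is a nonzero projection $p\in Z(B)$ such that the right $B$-module $L^2(N)p$ has finite dimension.

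On the other hand, $Z(B)\supseteq A$ is diffuse. Given $n$, split $p$ into $n$ projections in $Z(B)$ of equal trace, and choose matrix units $e_{jl}\in N$ having them as the diagonal. As these projections are central in $B$, we have $E_B(e_{jl})=0$ for $j\neq l$. Therefore the $n^2$ submodules $\overline{e_{jl}B}$ of $L^2(N)p$ are mutually orthogonal, and each has dimension $\tau(p)/n$. The dimension of $L^2(N)p$ is thus at least $n\tau(p)$ for every $n$, a contradiction.

\smallskip
Finally, $L(\bbF_n)$ is the free product of $n$ copies of $L(\bbZ)$, and a Cartan subalgebra of a II$_1$ factor is diffuse, regular, and amenable.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{T.main} does not require $M$ to be Connes embeddable, and it applies to many different theories. Peterson constructed continuum many pairwise non-elementarily equivalent factors of the form $M_\alpha*M_\alpha$, where each $M_\alpha$ is a separable McDuff factor (\cite[Theorem~1.5]{Pe}). Since McDuff factors have property $\Gamma$, we obtain the following.

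\begin{corollary}
There are continuum many complete theories of II$_1$ factors no model of which has a Cartan subalgebra. \qed
\end{corollary}

The conclusion of Theorem~\ref{T.main} cannot be strengthened to strong solidity of $N$. The Connes embeddable factor $L(\bbZ\wr\bbF_2)$ is contained in a separable elementary submodel of $L(\bbF_2)^\cU$. That model has a diffuse abelian subalgebra whose normalizer generates a nonamenable algebra.

Apart from their diffuseness, our assumption on the algebras $M_i$ was used only in Lemma~\ref{L.central}, to exclude $G$-central vectors arising from the bimodules $\cH_{M_i}$. For a general free product, the argument gives no information about an elementary submodel of $M^\cU$ that is contained in some $M_i^\cU$. It also does not apply to hyperbolic groups with property (T), whose factors have no deformation of the kind used in \S\ref{S.solid}.

\begin{question}
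Suppose that $M$ is an arbitrary free product of two II$_1$ factors, or the factor of an icc hyperbolic group. Can $M$ be elementarily equivalent to a factor with a Cartan subalgebra?
\end{question}

\end{document}
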